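# Tight Bounds for Distributed Planar Diameter and Okamura–Seymour Metric Compression

Claude

*Autonomous unpublished manuscript*

## Abstract

Li and Parter showed that the distances between $k$ sources on a face of an unweighted planar graph and $t$ arbitrary targets can be compressed. They used this to compute the diameter $D$ of a planar network in $\tilde O(D^5)$ CONGEST rounds. Later work reached $\tilde O(k^2+t)$ bits and $\tilde O(D^3)$ rounds.

We settle both problems up to logarithmic factors. We give a deterministic $O(D^2\log n)$-round algorithm for the diameter and all eccentricities, and a lower bound of $\Omega(\min\{D^2,n\}/\log n)$ rounds. We also show that the optimal size of the compression is $\tilde\Theta((kt)^{2/3}+k+t)$ bits, and that it can be achieved with $O(\log k)$ query time.

## 1. Introduction

Throughout, $G$ is a simple, connected, undirected, unweighted planar graph with $n\ge2$ vertices and diameter $D$. We write $[N]=\{1,\dots,N\}$. In the CONGEST model, $G$ is also the communication network. Vertices have unique $O(\log n)$-bit identifiers, and in each round a vertex may send $O(\log n)$ bits to each neighbour.

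In the *Okamura–Seymour compression problem*, we are given $k$ sources that are consecutive on a face of $G$, and $t$ arbitrary targets. The task is to encode all source–target distances.

### Previous results

- Li and Parter [LP19] proved that there are $O(k^3)$ distinct distance patterns to the sources. They derived an encoding of $\tilde O(\mathrm{poly}(k)\,D+t)$ bits and a randomized $\tilde O(D^5)$-round diameter algorithm.
- Mozes, Wallheimer and Weimann [MWW22] improved these bounds to $\tilde O(k^3+t)$ bits, with polylogarithmic query time, and $\tilde O(D^4)$ rounds.
- Fredslund-Hansen, Mozes and Weimann [FMW26] proved the tight bound $O(k^2)$ on the number of patterns. This gives the best previous bounds, $\tilde O(k^2+t)$ bits and $\tilde O(D^3)$ rounds.

Abboud, Censor-Hillel and Khoury [ACK16] asked whether the diameter of a planar network can be computed in $\tilde O(D)$ rounds. Abboud, Cohen-Addad and Klein [ACK20] ruled this out for *weighted* networks. For unweighted planar networks we know of no earlier lower bound beyond $\Omega(D)$.

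### New results

**Theorem 1.** There is a deterministic CONGEST algorithm that runs in $O(D^2\log n)$ rounds on every planar network, after which each vertex $u$ knows $\max_v d_G(u,v)$ and $\sum_v d_G(u,v)$. In particular, the diameter, radius and Wiener index can be computed in $O(D^2\log n)$ rounds.

**Theorem 2.** Let $30\le D\le n/4$. Consider unweighted $n$-vertex planar networks of diameter $D-2$, $D-1$ or $D$. Every randomized CONGEST algorithm that decides with probability at least $2/3$ whether the diameter is $D$ needs $\Omega(\min\{D^2,n\}/\log n)$ rounds.

A planar network can be collected at one vertex in $O(n)$ rounds. Hence the round complexity of planar diameter is $\tilde\Theta(\min\{D^2,n\})$, and the question of [ACK16] has a negative answer even without weights.

**Theorem 3.** Let $k\ge3$ and $t\ge1$.

(a) The source–target distances can be encoded in
$$O\Big(\big((kt)^{2/3}+k\big)\log k+t\log(kD)\Big)$$
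bits, so that any one distance can be decoded in $O(\log k)$ time on a word RAM.

(b) Every encoding needs $\Omega((kt)^{2/3}+k+t)$ bits on some instance with at most $k$ sources, at most $t$ targets and diameter $O(k)$.

| Problem | Best previous upper bound | This paper |
|---|---|---|
| Diameter (rounds) | $\tilde O(\min\{D^3,n\})$ | $\tilde\Theta(\min\{D^2,n\})$ |
| Compression (bits) | $\tilde O(\min\{k^2+t,\ kt\})$ | $\tilde\Theta((kt)^{2/3}+k+t)$ |
| Compression, $t=k$ | $\tilde O(k^2)$ | $\tilde\Theta(k^{4/3})$ |

Section 2 collects the facts about patterns. Sections 3 and 4 prove Theorems 1 and 2. Sections 5 and 6 prove Theorem 3.

## 2. Patterns and fingerprints

Two sets $X,Y\subseteq[N]$ *alternate* if there are $a<b<c<d$ with $a,c\in X\setminus Y$ and $b,d\in Y\setminus X$, or the same with $X$ and $Y$ exchanged. A family of sets of equal size is *weakly separated* if no two members alternate. A weakly separated family of $N/2$-subsets of $[N]$ has at most $N^2/4+1$ members [LZ98]; see [FMW26, Lemma 1] for a short proof.

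Let $H$ be a connected bipartite plane graph in which a simple cycle $c_0,c_1,\dots,c_N=c_0$ bounds a face. The *offset* of a vertex $v$ is $d_H(v,c_0)$, and its *pattern* is
$$X_v=\{i\in[N]: d_H(v,c_i)=d_H(v,c_{i-1})+1\}.$$
The *fingerprint* of a set $X$ is $\phi(X)=\big(\sum_{i\in X}i,\ \sum_{i\in X}i^2\big)$.

**Lemma 4.**

(a) $d_H(v,c_i)=d_H(v,c_0)+2|X_v\cap[i]|-i$. In particular, $|X_v|=N/2$.

(b) The patterns form a weakly separated family, so there are at most $N^2/4+1$ of them.

(c) If $u$ and $v$ are adjacent, then $|X_u\triangle X_v|\le2$.

(d) Distinct patterns have distinct fingerprints.

Part (b) is from [LP19, FMW26], and part (c) is from [MWW22]. Part (d) is an integer version of the plane embedding of weakly separated families in [OPS15]. We include the short proofs.

*Proof.* In a bipartite graph, the distances from $v$ to two adjacent vertices differ by exactly one. This gives (a).

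Fix $u,v$ and put $f(w)=d_H(u,w)-d_H(v,w)$. Then
$$f(c_i)-f(c_{i-1})=2\big(\mathbf 1_{X_u}(i)-\mathbf 1_{X_v}(i)\big).\tag{1}$$
The function $f$ does not increase along a shortest path towards $u$, and does not decrease along a shortest path towards $v$. So for every $\theta$, each of the sets $\{f\le\theta\}$ and $\{f>\theta\}$ is empty or connected. By planarity, no four vertices of the facial cycle lie alternately in these two sets.

Choose a minimum and a maximum of $f$ on the cycle. Along each of the two arcs from the minimum to the maximum, $f$ is nondecreasing. Indeed, if $w$ precedes $w'$ on such an arc and $f(w)>f(w')$, then the minimum, $w$, $w'$ and the maximum lie alternately in the two sets for $\theta=f(w')$.

Thus the nonzero increments in (1) form, cyclically, at most one positive block and one negative block. This proves (b). If $u,v$ are adjacent, then $f$ takes only the values $\pm1$, so each block has at most one element. This proves (c).

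For (d), let $X\ne Y$ be patterns and put $g=\mathbf 1_X-\mathbf 1_Y$. By (b), the nonzero values of $g$ change sign at most twice along $[N]$. So some polynomial $\psi$ of degree at most two satisfies $\psi(i)g(i)>0$ whenever $g(i)\neq0$, and hence $\sum_i\psi(i)g(i)>0$. If $\phi(X)=\phi(Y)$, this sum would be zero, because also $|X|=|Y|$. ∎

## 3. The algorithm

Like [LP19], we use divide and conquer on separators made of BFS-tree paths. The saving comes from learning all $O(D^2)$ patterns with $O(1)$ messages per pattern on each edge, although each pattern can have $\Theta(D)$ bits.

### 3.1 Learning all patterns

**Lemma 5.** Let the graph $H$ of Section 2 be a CONGEST network. Suppose that $N$ and the diameter of $H$ are at most a known bound $L$, and that each $c_i$ knows its index. Suppose some vertices have a colour in $[6]$. In $O(L^2)$ rounds, deterministically, every vertex $u$ can learn:

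1. all distances $d_H(u,c_i)$ and $d_H(c_i,c_j)$;
2. all patterns, as explicit subsets of $[N]$;
3. for each pattern and colour, the number of vertices with that pattern and colour, and the sum and maximum of their offsets.

*Proof.* Run a BFS from each $c_i$ in turn, and then broadcast the $N^2$ values $d_H(c_i,c_j)$. This takes $O(L^2)$ rounds and gives item 1. Every vertex now knows its own pattern and the pattern of $c_0$.

Let $p(v)$ be the parent of $v$ in the BFS tree rooted at $c_0$. Each $v\ne c_0$ learns $X_{p(v)}$ in $O(N)$ rounds.

Each vertex $v$ creates a record with key $\phi(X_v)$. The record holds the contribution of $v$ to the statistics in item 3, and the *witness*
$$\big(d_H(v,c_0),\ \phi(X_{p(v)}),\ X_v\triangle X_{p(v)}\big).$$
The witness of $c_0$ has first entry $0$ and no other entries. By Lemma 4(c), a record fits in $O(1)$ messages. Records with the same key are merged by combining their statistics and keeping a witness with the smallest first entry.

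There are $K=O(N^2)$ keys. We merge all records at $c_0$ by the standard sorted convergecast, counting one step per record sent. Each vertex sends to its parent the merged records of its subtree in increasing key order, followed by an end marker. It can send its next item whenever it holds an unprocessed item from every child.

To bound the time, rank the keys $1,\dots,K$ and give the end marker rank $K+1$. We claim that a vertex of height $h$ has sent an item of rank at least $j$ by step $h+j$. By induction, at the end of step $h+j-1$ each child has sent an item of rank at least $j$. If $j>1$, the vertex itself has sent one of rank at least $j-1$. So either it has already reached rank $j$, or it can send its next item. This proves the claim. The convergecast and a broadcast of the merged records therefore take $O(K+L)$ rounds.

By Lemma 4(d), keys correspond bijectively to patterns. Each vertex decodes the keys in increasing order of the first entry of their witnesses. The key whose witness has first entry $0$ belongs to the known pattern of $c_0$. If a witness comes from $v\neq c_0$, then the key $\phi(X_{p(v)})$ has a witness with a strictly smaller first entry. So $X_{p(v)}$ has already been decoded, and the stored symmetric difference gives $X_v$. ∎

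### 3.2 Decomposing the network

We use a decomposition in the style of Thorup [Tho04], in which each piece is bounded by $O(1)$ tree paths. We describe it through intervals of a tour, which makes it easy to compute deterministically.

Compute a planar embedding of $G$, that is, the cyclic order of the edges at each vertex. The deterministic algorithm of Ghaffari and Haeupler [GH16] does this in $O(D\log n)$ rounds. In $O(D)$ further rounds, compute a BFS tree $T$, the number $n$, and the depth of $T$. The depth lies between $D/2$ and $D$, and we use it to synchronize all phases.

**The tour.** Each edge $uv$ has two *darts*, $(u,v)$ with tail $u$ and $(v,u)$ with tail $v$. Walking around $T$ orders all darts cyclically:

- If $uv\notin T$, the successor of $(u,v)$ is the next dart around $u$.
- If $uv\in T$, the successor of $(u,v)$ is the dart after $(v,u)$ around $v$.

Number the darts $1,\dots,2|E|$ in this order, starting at the root. Let $w_{p-1}$ be the tail of dart $p$, and put $w_{2|E|}=w_0$. The closed walk $w_0,w_1,\dots$ traverses each tree edge once in each direction and stands still at non-tree darts.

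The non-tree edges are disjoint arcs in the disc obtained by removing a thin neighbourhood of $T$ from the sphere. So their pairs of darts are nested like parentheses. Put $\sigma(p)=+1$ or $-1$ if $p$ is the earlier or later dart of a non-tree edge, and $\sigma(p)=0$ for tree darts.

The darts with tails in a given rooted subtree of $T$ form an interval. Hence one upward and one downward pass on $T$ compute prefix sums along the tour. In $O(D)$ rounds, both ends of each dart learn its number $p$ and the sum $\sum_{p'\le p}\sigma(p')$.

For an interval $I=[a,b]$ of darts, let $T_I$ be the subtree of $T$ traced by $w_{a-1},\dots,w_b$. The *spine* of $I$ is the path in $T_I$ from $w_{a-1}$ to $w_b$. Its edges are the tree edges with exactly one dart in $I$.

**Lemma 6.** If a vertex $v$ of $T_I$ is the tail of a dart outside $I$, then $v$ lies on the spine of $I$.

*Proof.* Otherwise $w_{a-1}$ and $w_b$ lie in one component of $T-v$, joined to $v$ by an edge $e$. The walk along $I$ and the complementary walk from $w_b$ to $w_{a-1}$ both visit $v$. So each traverses $e$ twice. But the whole tour traverses $e$ only twice. ∎

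**Pieces.** A set of darts is *closed* if it contains both darts or neither dart of each non-tree edge. Two intervals are *linked* if some non-tree edge has a dart in each.

A *piece* $P$ is a collection of at most three disjoint nonempty intervals that is connected under linking and has a closed union. We also write $P$ for this union. Let $G_P$ be the subgraph formed by the edges with a dart in $P$. The *boundary* $\partial P$ is the set of vertices of $G_P$ that are tails of darts outside $P$.

The trees $T_I$ of the intervals of $P$ lie in $G_P$. Since $P$ is closed, they cover its vertices. Each has diameter at most $2D$, and they are joined by the linking edges. Thus $G_P$ is connected and has diameter at most $6D+2$.

The root piece is the single interval of all darts. A piece with at most two darts is a leaf.

**Lemma 7.** Every non-leaf piece $P$ can be partitioned into child pieces with at most six intervals in total, so that the resulting recursion has depth $O(\log n)$. If the vertices of $G_P$ know the intervals of $P$, they can learn its children in $O(D)$ rounds on $G_P$.

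*Proof.* Let $p_1<\dots<p_M$ be the darts of $P$, and put $\eta(j)=\sum_{i\le j}\sigma(p_i)$. Since $P$ is closed, $\eta\ge0$ and $\eta(0)=\eta(M)=0$.

Divide the indices into three blocks $(0,g_1]$, $(g_1,g_2]$ and $(g_2,M]$. If $P$ has three intervals, the blocks are those intervals. Otherwise take $g_1=\lfloor M/3\rfloor$ and $g_2=\lfloor2M/3\rfloor$.

Let $y$ minimize $\eta$ on $[g_1,g_2]$. Let $x\le g_1$ be the largest index with $\eta(x)\le\eta(y)$, and let $z\ge g_2$ be the smallest index with $\eta(z)\le\eta(y)$. Since $\eta$ changes by at most one per step,
$$\eta(x)=\eta(y)=\eta(z)=\min_{x\le j\le z}\eta(j).$$
So the index ranges $(x,y]$ and $(y,z]$ are balanced strings of parentheses. Consequently the three parts
$$(x,y],\qquad (y,z],\qquad (0,x]\cup(z,M]$$
are closed. Each of them avoids one of the three blocks.

Cut the intervals of $P$ at $x,y,z$, which yields at most six nonempty intervals. The children of $P$ are the components of the three parts under linking. They are closed. There are two cases.

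- If $P$ has three intervals, each part has at most two.
- If $P$ has at most two intervals, each part has at most three. It also has at most $M-\lfloor M/3\rfloor\le4M/5$ darts, since $M\ge3$.

Thus the children are pieces, and sizes shrink by a factor $4/5$ at least once every two levels.

For the implementation, broadcast in $G_P$ the global prefix sums of $\sigma$ at the ends of the intervals of $P$. The tail of $p_j$ can then compute $j$ and $\eta(j)$. A constant number of aggregations on a BFS tree of $G_P$ find $y,x,z$ and the linked pairs of new intervals. ∎

### 3.3 Processing a piece

The *home* of a vertex is the first dart of which it is the tail. A vertex is a *resident* of a piece if its home lies in that piece. The residents of a piece are partitioned among its children.

We process pieces from the root downwards, maintaining the following invariant.

> Every vertex of $G_P$ knows the intervals of $P$, a set $S_0\supseteq\partial P$, and all distances $d_G$ between vertices of $S_0$.

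It holds at the root with $S_0=\emptyset$.

**Lemma 8.** Suppose the invariant holds for a non-leaf piece $P$. In $O(D^2)$ rounds on $G_P$ we can establish it for the children of $P$. In the same time, each resident $u$ of $P$ learns the maximum and the sum of $d_G(u,v)$ over the residents $v$ of the children other than its own.

*Proof.* **Step 1: a connected separator.** Compute the children, and choose a leader in $G_P$. Take the union of the spines of the at most six child intervals, a shortest path in $G_P$ from an end of each spine to the leader, and one edge of $G_P$ at the leader. This is a connected subgraph with $O(D)$ vertices. Let $R$ be a spanning tree of it and put $S=V(R)$. All of this takes $O(D)$ rounds.

By Lemma 6, $S$ contains $\partial P$ and the boundary of every child. This has two consequences.

- **(S1)** If $v\in V(G_P)\setminus S$, then every edge of $G$ at $v$ belongs to $G_P$.
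- **(S2)** Every path in $G$ between residents of different children meets $S$.

Property (S1) holds because $v\notin\partial P$. For (S2), let the path start at a resident of the child $P'$. Let $w$ be its first vertex that is the tail of a dart outside $P'$. Such a vertex exists, because the home of the last vertex is outside $P'$. Either $w$ is the first vertex of the path, or it is entered by a dart of $P'$. In both cases $w\in V(G_{P'})$, so $w\in\partial P'\subseteq S$.

**Step 2: cutting along $R$.** Cut the plane graph $G_P$ open along $R$. Each $s\in S$ is replaced by its *corners*, one for each angular sector between consecutive edges of $R$ at $s$. Each edge of $R$ is doubled. Every other edge at $s$ is attached to the corner of its sector. The doubled edges form a simple cycle through all corners, and this cycle bounds a face.

Subdivide every edge once, and call the result $H$. It is a bipartite plane graph with a facial cycle $c_0,\dots,c_N$, where $N=4|E(R)|=O(D)$. Put $\delta=d_H/2$, and write $\bar c\in S$ for the vertex that gave rise to a corner $c$.

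Measured by $\delta$, every walk between non-subdivision vertices of $H$ projects to a walk of the same length in $G_P$. Conversely, every path in $G_P$ with no inner vertex in $S$ lifts to a path of the same length in $H$. In particular, every vertex of $H$ is within distance $O(D)$ of the facial cycle, so $H$ has diameter $O(D)$.

Each vertex simulates its own corners, and each subdivision vertex is simulated by an end of its edge. One round on $H$ then takes $O(1)$ rounds on $G_P$. Number the facial cycle by passing a token around it, and broadcast the map $c\mapsto\bar c$.

For a resident $v$, let $\hat v=v$ if $v\notin S$, and otherwise let $\hat v$ be any one corner of $v$. Colour $\hat v$ by the child of which $v$ is a resident. Now apply Lemma 5 to $H$.

**Step 3: distances within $S$.** Every vertex locally builds a weighted graph on $S$ with two kinds of edges:

- an edge $\bar c\,\bar c'$ of length $\delta(c,c')$ for every pair of corners $c,c'$;
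- an edge $ss'$ of length $d_G(s,s')$ for all $s,s'\in S\cap S_0$.

We claim that its distances equal $d_G$. They are at least $d_G$, because every edge represents a walk in $G$.

Conversely, take a shortest path in $G$ between two vertices of $S$, and cut it at its vertices in $S$. By (S1), each segment has either all its edges in $G_P$ or none. In the first case the segment lifts to $H$. In the second case both its ends lie in $\partial P\subseteq S_0$. Either way, the weighted graph has an edge between its ends that is no longer than the segment. This proves the claim and establishes the invariant for the children, with $S$ as their set $S_0$.

**Step 4: distances between children.** For residents $u,v$ of different children,
$$d_G(u,v)=\min_{\text{corners }c,c'}\big[\delta(\hat u,c)+d_G(\bar c,\bar c')+\delta(c',\hat v)\big].\tag{2}$$
Indeed, every term is the length of a $u$–$v$ walk in $G$. Conversely, a shortest $u$–$v$ path meets $S$ by (S2). By (S1), its parts before the first and after the last vertex of $S$ lie in $G_P$, and so they lift to $H$. If $u\in S$, take $c=\hat u$, and similarly for $v$.

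Substituting Lemma 4(a) into (2) gives
$$d_G(u,v)=\tfrac12d_H(\hat v,c_0)+F_u(X_{\hat v}),$$
where
$$F_u(X)=\min_{\text{corners }c_i,c_j}\big[\delta(\hat u,c_i)+d_G(\bar c_i,\bar c_j)+|X\cap[j]|-j/2\big].$$
The vertex $u$ can evaluate $F_u$ on every pattern. The statistics from Lemma 5 then give it the required maximum and sum. ∎

### 3.4 Proof of Theorem 1

The pieces of one level have disjoint sets of darts, so each edge lies in at most two of their graphs. We can therefore apply Lemma 8 to all pieces of a level in parallel, in $O(D^2)$ rounds. There are $O(\log n)$ levels.

Two distinct vertices $u,v$ are both residents of the root. Either there is exactly one piece at which they become residents of different children, or they are residents of the same leaf. In the first case, Lemma 8 accounts for the pair exactly once.

In the second case, the leaf consists of their two home darts. These are either consecutive darts with different tails, or the two darts of one non-tree edge. So $u$ and $v$ are adjacent, and they account for each other locally.

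Each vertex combines its partial maxima and sums. One final aggregation on $T$ gives the diameter, radius and Wiener index. ∎

## 4. The round lower bound

We reduce from set disjointness, following the framework of [FHW12]. The weighted construction of [ACK20] likewise uses a cut of constant size. Our construction places $\Theta(D^2)$ input bits on each side of a three-edge cut, without weights.

*Proof of Theorem 2.* Put
$$q=\big\lfloor\min\{D/8,\sqrt{n/120}\}\big\rfloor\ge1,\qquad \ell=D-4q-4\ge1.$$

**The core.** Let $\Delta$ be the triangular grid on
$$\{x\in\mathbb Z_{\ge0}^3:x_1+x_2+x_3=3q\},$$
where two points are adjacent if they differ by $e_i-e_j$ for some $i\ne j$. Its metric is $\frac12\|x-y\|_1$. So its diameter is $3q$, and the distance from $x$ to the $i$th corner $3qe_i$ is $3q-x_i$.

Let $U=\{x\in\Delta: x_1,x_2,x_3\le2q\}$ be the central hexagon. It has $3q^2+3q+1$ points, and $x\mapsto x^*=(2q,2q,2q)-x$ is a bijection of $U$.

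Take two copies $\Delta^A,\Delta^B$ of $\Delta$. For $i=1,2,3$, join their $i$th corners by a *connector* path of length $\ell$. The resulting *core* is planar, since it can be drawn on a triangular prism. We claim that
$$d(x^A,y^B)=\ell+\min_i\,(6q-x_i-y_i).\tag{3}$$
The upper bound follows by using connector $i$. For the lower bound, any $x^A$–$y^B$ path traverses some connector $i$ completely. Identify the two grids and collapse each connector to its corner. The rest of the path becomes a walk in $\Delta$ from $x$ to $y$ through corner $i$. Its length is at least $6q-x_i-y_i$.

The three quantities $6q-x_i-y_i$ sum to $12q$. So (3) is at most $\ell+4q$, with equality exactly when $x\in U$ and $y=x^*$.

All other core distances are at most $\ell+3q$. This is immediate for two vertices of one grid, and for a connector vertex and a grid vertex. Any two connector vertices lie on a common cycle of length $2\ell+6q$.

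**The inputs.** Alice and Bob hold $a,b\in\{0,1\}^U$. To *attach a bit* at a vertex $w$, add a path $w,w',w''$ with two new vertices, and add the edge $ww''$ if the bit is $0$. Then $d(w,w'')$ is one plus the bit.

For each $x\in U$, attach $a_x$ at $x^A$ and $b_x$ at $(x^*)^B$. The number of vertices is now
$$2\binom{3q+2}{2}+4|U|+3(\ell-1)=21q^2+9q-9+3D\le30q^2+3D\le n.$$
Add leaves at one corner of $\Delta^A$ until there are exactly $n$ vertices.

The graph is planar and the core distances are unchanged. Every added vertex is within distance $2$ of its attachment point, with equality only for a vertex $w''$ whose bit is $1$. Hence the diameter lies between $\ell+4q+2=D-2$ and $\ell+4q+4=D$. It equals $D$ exactly when $a_x=b_x=1$ for some $x\in U$.

**The simulation.** Bob simulates $\Delta^B$ and the vertices attached to it, and Alice simulates the rest. Only three edges join the two sides. An $r$-round algorithm therefore gives a protocol for set disjointness on $|U|$ elements with $O(r\log n)$ bits. Every such bounded-error protocol needs $\Omega(|U|)$ bits [KS92, Raz92]. Since $|U|=\Omega(\min\{D^2,n\})$, the theorem follows. ∎

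## 5. The compression scheme

A *rank query* for a set $X\subseteq[N]$ asks for $|X\cap[i]|$. By Lemma 4(a), distance queries reduce to rank queries on patterns. In this section a *word* has $O(\log N)$ bits. We will prove the following.

**Proposition 9.** Let $N\ge4$ be even. A weakly separated family $\mathcal C$ of $t\geq1$ distinct $N/2$-subsets of $[N]$ can be stored in $O((Nt)^{2/3}+N)$ words, so that rank queries take $O(\log N)$ time.

We first divide the family into groups in which only a few coordinates vary. We then store small subfamilies of each group together.

### 5.1 Tools

We use three known results.

**Range counting [Cha88].** A set of $p=N^{O(1)}$ points with one-word coordinates can be stored in $O(p+1)$ words, so that the points in an axis-parallel rectangle can be counted in $O(\log N)$ time.

**Planar divisions [Fre87].** For $1\le r\le M$, the edges of an $M$-vertex planar graph can be partitioned into $O(M/r)$ regions. Each region has $O(r)$ vertices, of which $O(\sqrt r)$ are shared with other regions.

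**Plabic graphs [OPS15, Pos06].** Let $\mathcal C$ be as in Proposition 9. There is a connected graph $\Gamma$ embedded in a disc, with $O(N^2)$ vertices and maximum degree three. It has walks $W_1,\dots,W_N$, called *strands*, and each of its faces in the disc is labelled by a subset of $[N]$. These satisfy:

- **(P1)** Every member of $\mathcal C$ is a face label.
- **(P2)** $\Gamma$ meets the boundary of the disc in $N$ vertices of degree one. Every strand starts and ends at such a vertex. Together, the strands traverse each edge exactly twice.
- **(P3)** The labels on the two sides of an edge $e$ agree outside $\{i:W_i\text{ uses }e\}$.

To obtain this formulation, extend $\mathcal C$ to a maximal weakly separated family. By [OPS15, Theorems 1.6 and 3.3], this family has $N^2/4+1$ members and is the set of face labels of a reduced plabic graph for the uniform matroid. Such a graph has no closed strands, and a label records the strands that have the face on their left. The standard moves of [Pos06] make all interior vertices trivalent without changing the labels. Euler's formula then gives $O(N^2)$ vertices. The graph is connected because its strands join antipodal boundary vertices, so any two of them meet.

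### 5.2 Groups with few varying coordinates

**Lemma 10.** For each integer $1\le b\le N$, there are pairs $(B_1,Z_1),\dots,(B_J,Z_J)$ of subsets of $[N]$, with $J=O(N^2/b^2)$, such that:

1. $|Z_j|=O(b)$ for all $j$, and $|B_j\triangle B_{j+1}|=O(b)$ for all $j<J$;
2. every $X\in\mathcal C$ satisfies $X\setminus Z_j=B_j$ for some $j$.

*Proof.* In $\Gamma$, subdivide each of the $N$ edges at the boundary of the disc into $N$ edges. Properties (P1)–(P3) are preserved. The graph now has between $N^2$ and $O(N^2)$ vertices, and every strand uses at least $N$ distinct edges.

Take a planar division with $r=b^2$. Call each connected component of a region a *cluster*. For a connected subgraph $Q$, let $Z(Q)$ be the set of indices of the strands that visit a vertex of $Q$.

The labels of all faces incident with vertices of $Q$ agree outside $Z(Q)$. This holds for the faces around one vertex by (P3), and it extends to all of $Q$ because adjacent vertices share a face. Write $B(Q)$ for this common part of the labels outside $Z(Q)$.

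Fix a region. A strand that visits one of its clusters either lies entirely in that cluster, or visits a vertex of the cluster that is shared with another region. The region has $O(b^2)$ edges, so by (P2) only $O(b^2/N)=O(b)$ strands lie entirely in it. It has $O(b)$ shared vertices, each visited by at most six strands. Its clusters are vertex-disjoint. Thus $|Z(Q)|$, summed over the clusters of the region, is $O(b)$. In particular,
$$|Z(Q)|=O(b)\ \text{ for each cluster }Q,\qquad \sum_{\text{all clusters }Q}|Z(Q)|=O(N^2/b).\tag{4}$$

Call two clusters adjacent if they share a vertex. Since $\Gamma$ is connected, this adjacency graph has a spanning tree. Root the tree and take its Euler tour. Give each traversal of the edge between a cluster $Q$ and its parent the cost $|Z(Q)|$.

Cut the tour into consecutive subwalks, ending a subwalk as soon as its cost reaches $b$. By (4), there are $J=O(N^2/b^2)$ subwalks, each of cost $O(b)$. If there is only one cluster, use one trivial subwalk.

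Let $Q_j$ be the union of the clusters visited by the $j$th subwalk. It is connected. Put $Z_j=Z(Q_j)$ and $B_j=B(Q_j)$. The subwalk traverses the parent edge of every cluster it visits, except the highest one. So $|Z_j|=O(b)$ by (4).

Consecutive subwalks share a cluster, and hence a face. Therefore $B_j\triangle B_{j+1}\subseteq Z_j\cup Z_{j+1}$, which proves item 1. Every face is incident with a vertex of some $Q_j$, so (P1) gives item 2. ∎

### 5.3 Small subfamilies

The next lemma uses the repeated stable sorting known as the positional Burrows–Wheeler transform [Dur14].

**Lemma 11.** Let $Y_1,\dots,Y_g$ be subsets of $Z\subseteq[N]$, no two of which alternate. They can be stored in $O(g^2+|Z|)$ words, so that rank queries take $O(\log N)$ time.

*Proof.* Write $Z=\{z_1<z_2<\cdots\}$ and list the sets in any order. At step $i$, move the sets containing $z_i$ to the front, preserving the order among the moved sets and among the others. Let $m_i$ be the number of sets containing $z_i$, and let $\pi_i(Y)$ be the position of $Y$ after step $i$. Then
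$$z_i\in Y\iff\pi_i(Y)\le m_i.\tag{5}$$

A set $Y$ overtakes $Y'$ at step $i$ only if $z_i\in Y\setminus Y'$. Four changes in their relative order would make $Y$ and $Y'$ alternate, so there are at most three. Hence each sequence $i\mapsto\pi_i(Y)$ consists of at most $3g$ constant runs.

Store $Z$ in sorted order, and store the points $(i,m_i)$ for range counting. For each run of each set $Y$, store its first index $a$, its value $\pi$, and $|Y\cap\{z_1,\dots,z_{a-1}\}|$. This takes $O(g^2+|Z|)$ words.

To answer a query, find the last $z_i$ not exceeding the query position; if there is none, the answer is zero. Find the run containing $i$. By (5), the answer is the stored count plus the number of points in $[a,i]\times[\pi,\infty)$. ∎

### 5.4 Proofs of Proposition 9 and Theorem 3(a)

*Proof of Proposition 9.* Apply Lemma 10, and assign each $X\in\mathcal C$ to one index $j$ with $X\setminus Z_j=B_j$. Then
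$$|X\cap[i]|=|B_j\cap[i]|+|X\cap Z_j\cap[i]|.$$

For the first term, put $B_0=\emptyset$. Store the points $(j,a)$ with $a\in B_j\setminus B_{j-1}$ in one range-counting structure, and those with $a\in B_{j-1}\setminus B_j$ in another. Then $|B_j\cap[i]|$ is the difference of the two counts in $[j]\times[i]$. This takes $O(N+Jb)$ words.

For the second term, divide the sets assigned to $j$ into batches of size $g=\lceil\sqrt b\,\rceil$, with at most one smaller batch. Their restrictions to $Z_j$ do not alternate, so Lemma 11 stores each batch in $O(b)$ words. There are at most $J+t/g$ batches. Each set also stores its index $j$ and its location in its batch.

The total number of words is
$$O\big(N+N^2/b+t\sqrt b\big).$$
We have $t\le N^2/4+1\le N^2$. Choose $b=\min\{N,\lceil(N^2/t)^{2/3}\rceil\}$. Then $t\sqrt b=O((Nt)^{2/3})$ and $N^2/b\le N+(Nt)^{2/3}$. ∎

*Proof of Theorem 3(a).* Let $s_1,\dots,s_k$ be the sources, in order along the face. Inside that face, draw a new path $s'_1,\dots,s'_k$ and the edges $s_is'_i$. Add a second path of $k$ edges from $s'_k$ to $s'_1$, so that the two new paths bound a face. The second path gives no shortcut, and the distance from any $v\in V(G)$ to $s'_i$ is $d_G(v,s_i)+1$.

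Subdivide every edge once. We obtain a graph as in Section 2, with $N=4k-2$ and $c_{2i-2}=s'_i$. By Lemma 4(a),
$$d_G(v,s_i)=d_G(v,s_1)+|X_v\cap[2i-2]|-(i-1).$$
Store the distinct patterns of the targets using Proposition 9. For each target $v$, store $d_G(v,s_1)$ and the index of its pattern, in $O(\log(kD))$ bits. ∎

The theorem concerns size and query time. We do not claim the near-linear construction time of the earlier, larger encodings.

## 6. The compression lower bound

We perturb a point–line configuration with many incidences. This way of producing many pseudoline configurations appears in work of Fox, Pach and Suk [FPS24], and the grid below is due to Elekes [Ele02].

We use one standard fact. Consider an arrangement of pseudolines in which every two cross exactly once. Its *cell graph* has a vertex for each cell, with two cells adjacent when they share an edge of the arrangement. The distance between two cells in this graph equals the number of pseudolines separating them [BLSWZ99, §4.2].

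*Proof of Theorem 3(b).* It suffices to prove each of the three terms separately, by counting distance matrices.

Take a cycle of $k$ sources. Joining one outside target to an arbitrary nonempty set of sources gives $2^k-1$ distinct matrices. Attaching each of $t$ targets as a leaf to either $s_1$ or $s_2$ gives $2^t$ distinct matrices. This proves the bound $\Omega(k+t)$.

Now put
$$\alpha=\Big\lfloor\Big(\frac{t^2}{2k}\Big)^{1/3}\Big\rfloor,\qquad\beta=\Big\lfloor\Big(\frac{k^2}{2t}\Big)^{1/3}\Big\rfloor.$$
If $\alpha<2$, then $(kt)^{2/3}=O(k)$. If $\beta<2$, then $(kt)^{2/3}=O(t)$. So assume $\alpha,\beta\ge2$.

Take the points $[\alpha]\times[2\alpha\beta]$, and the lines $y=\mu x+\nu$ with $\mu\in[\beta]$ and $\nu\in[\alpha\beta]$. There are $2\alpha^2\beta\le t$ points and $\lambda=\alpha\beta^2\le k/2$ lines. Every line contains $\alpha$ of the points, so the number of incidences is
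$$I=\alpha^2\beta^2=\Omega((kt)^{2/3}).$$
Apply a generic projective transformation, so that every two lines cross, and orient the lines.

Around each point $p$, choose a small disc centred at $p$ that meets only the lines through $p$. Make these discs disjoint. For each line through $p$, replace its part in the disc by a two-segment path with the same ends that passes slightly to one side of $p$. The side is chosen independently for each incidence, giving $2^I$ choices.

For sufficiently small bends, every choice gives a pseudoline arrangement. Two bent paths in one disc cross, because their ends interleave. They cannot meet twice, because the segment between two common points would be nearly parallel to both original lines. Outside the discs nothing changes.

Take the cell graph of this arrangement. It is planar and has diameter at most $\lambda$. Its $2\lambda\le k$ unbounded cells form a cycle bounding a face; these are the sources. We number them using the unbounded rays, so the numbering does not depend on the bends. For each point $p$, attach a target $v_p$ as a leaf to the cell containing $p$.

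For each pseudoline, fix two sources that are adjacent across one of its rays. No other pseudoline separates these two sources. So $v_p$ is strictly closer to the one on its own side of that pseudoline. The distance matrix therefore determines all $I$ choices.

There are thus $2^I$ distinct matrices, and some encoding has $\Omega(I)=\Omega((kt)^{2/3})$ bits. All the instances used have diameter $O(k)$. ∎

## References

- **[ACK16]** A. Abboud, K. Censor-Hillel, S. Khoury. Near-linear lower bounds for distributed distance computations, even in sparse networks. DISC 2016.
- **[ACK20]** A. Abboud, V. Cohen-Addad, P. N. Klein. New hardness results for planar graph problems in P and an algorithm for sparsest cut. STOC 2020.
- **[BLSWZ99]** A. Björner, M. Las Vergnas, B. Sturmfels, N. White, G. M. Ziegler. *Oriented Matroids*, 2nd ed. Cambridge University Press, 1999.
- **[Cha88]** B. Chazelle. A functional approach to data structures and its use in multidimensional searching. *SIAM J. Comput.* 17, 1988.
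- **[Dur14]** R. Durbin. Efficient haplotype matching and storage using the positional Burrows–Wheeler transform (PBWT). *Bioinformatics* 30, 2014.
- **[Ele02]** G. Elekes. Sums versus products in number theory, algebra and Erdős geometry. In *Paul Erdős and His Mathematics II*, 2002.
- **[FHW12]** S. Frischknecht, S. Holzer, R. Wattenhofer. Networks cannot compute their diameter in sublinear time. SODA 2012.
- **[FMW26]** V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187, 2026.
- **[FPS24]** J. Fox, J. Pach, A. Suk. Enumeration of intersection graphs of $x$-monotone curves. Graph Drawing 2024.
- **[Fre87]** G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. *SIAM J. Comput.* 16, 1987.
- **[GH16]** M. Ghaffari, B. Haeupler. Distributed algorithms for planar networks I: Planar embedding. PODC 2016.
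- **[KS92]** B. Kalyanasundaram, G. Schnitger. The probabilistic communication complexity of set intersection. *SIAM J. Discrete Math.* 5, 1992.
- **[LP19]** J. Li, M. Parter. Planar diameter via metric compression. STOC 2019; arXiv:1912.11491.
- **[LZ98]** B. Leclerc, A. Zelevinsky. Quasicommuting families of quantum Plücker coordinates. *Amer. Math. Soc. Transl. Ser. 2*, 181, 1998.
- **[MWW22]** S. Mozes, N. Wallheimer, O. Weimann. Improved compression of the Okamura–Seymour metric. ISAAC 2022.
- **[OPS15]** S. Oh, A. Postnikov, D. E. Speyer. Weak separation and plabic graphs. *Proc. London Math. Soc.* 110, 2015. Theorem numbers follow arXiv:1109.4434.
- **[Pos06]** A. Postnikov. Total positivity, Grassmannians, and networks. arXiv:math/0609764, 2006.
- **[Raz92]** A. A. Razborov. On the distributional complexity of disjointness. *Theoret. Comput. Sci.* 106, 1992.
- **[Tho04]** M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51, 2004.
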